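\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\DOZZ}{C^{\rm DOZZ}_{\gamma,\mu}}
\renewcommand{\Re}{\operatorname{Re}}
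\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Conformal Bootstrap on the Annulus in the Full Seiberg Range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conformal bootstrap formula for the Liouville annulus with one insertion on each
boundary circle, for all weights allowed by the Seiberg bound. When a weight is negative, the
integral over the spectrum must be completed by finitely many discrete terms, which we compute.
This settles a problem left open by B.~Wu. The proof also gives the following results:

1) for central charge $c>25$ and in every genus, Virasoro conformal blocks converge in the whole
plumbing polydisc, for all complex external weights and all non-degenerate complex internal weights;

2) these blocks satisfy explicit growth bounds at large momenta;

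3) the annulus two-point function continues meromorphically beyond the Seiberg bound.

As an application, we prove the bootstrap formula with discrete terms that A.~and Al.~Zamolodchikov
predicted for the four-point function on the sphere.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Liouville conformal field theory (LCFT) goes back to Polyakov \cite{Pol}. On a surface $(\Sigma,g)$
with boundary, it is the path integral with action
\[
\frac1{4\pi}\int_\Sigma\big(|d\phi|_g^2+QK_g\phi+4\pi\mu e^{\gamma\phi}\big)\,{\rm dv}_g
+\frac1{2\pi}\int_{\partial\Sigma}\big(Qk_g\phi+2\pi\mu_\partial e^{\frac\gamma2\phi}\big)\,{\rm d}\ell_g .
\]
Throughout the paper $\gamma\in(0,2)$, $\mu>0$, $\mu_\partial>0$, $\N=\{0,1,2,\dots\}$, and
\[
b=\tfrac\gamma2,\qquad Q=b+b^{-1},\qquad c_{\rm L}=1+6Q^2,\qquad
\Delta_\alpha=\tfrac\alpha2\big(Q-\tfrac\alpha2\big),\qquad \Lambda=b\N+b^{-1}\N .
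\]
The mathematical solution of LCFT came in stages: the construction of the correlation functions
\cite{DKRV,Remy}, the structure constants \cite{KRV,ARSZ}, and the bootstrap formulas
\cite{GKRV,GKRV21,Wu,GRW}. These formulas are proved as Plancherel identities, which leaves two
restrictions.
\begin{itemize}
\item Every piece of the cut surface needs a square integrable amplitude. This is stronger than
the Seiberg bound, under which the correlation function exists.
\item Apart from a few special cases, the conformal blocks are only known to converge for almost
every real momentum, and for a restricted set of external weights.
\end{itemize}
We remove the second restriction in general. We remove the first one for the annulus two-point
function and for the sphere four-point function.

Consider the annulus $\A_q^1=\{q\le|z|\le1\}$, $q\in(0,1)$, with metric $g_\A=|dz|^2/|z|^2$. Let
$\mu_\partial=\mu_1$ on the outer circle and $\mu_\partial=\mu_2$ on the inner circle. For
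$|s_1|=|s_2|=1$ put
\[
Z(\beta_1,\beta_2):=\Big\langle V_{\frac{\beta_1}2}(s_1)\,V_{\frac{\beta_2}2}\big(\tfrac q{s_2}\big)
\Big\rangle^{\A^1_q}_{g_\A,\mu,\mu_\partial},
\]
where $V_{\beta/2}=e^{\frac\beta2\phi}$ is normalized as in \cite{Wu}. It is defined under the
{\bf Seiberg bound}
\begin{equation}\label{seiberg}
\beta_1<Q,\qquad \beta_2<Q,\qquad \beta_1+\beta_2>0 .
\end{equation}
The {\bf bulk-boundary correlator} $G^{\mu_\partial}(\alpha,\beta)$ is defined on the upper
half-plane by
\[
\big\langle e^{\alpha\phi(z)}e^{\frac\beta2\phi(s)}\big\rangle
=G^{\mu_\partial}(\alpha,\beta)\,|z-\bar z|^{\Delta_\beta-2\Delta_\alpha}|z-s|^{-2\Delta_\beta}
\]
when $\alpha,\beta<Q$ and $\alpha+\frac\beta2>Q$, and by analytic continuation elsewhere.

We next recall the {\bf torus conformal blocks}. Let $\cV_h$ be the Virasoro Verma module of central
charge $c_{\rm L}$ with highest weight vector $v_h$. It has a basis $L_{-\nu}v_h$ indexed by Young
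diagrams, and $F_h(\nu,\nu')$ denotes the Shapovalov matrix in this basis. For $\Delta\in\C$, let
$W_\Delta$ be the bilinear form on $\cV_h\times\cV_{h'}$ determined by
\begin{equation}\label{vertex}
W_\Delta(v_h,v_{h'})=1,\qquad
W_\Delta\big((L_{-n}-L_0)x,y\big)=W_\Delta\big(x,(L_n-L_0+n\Delta)y\big)\quad(n\in\Z).
\end{equation}
The torus $k$-point block is the following power series in $q_1,\dots,q_k$, with indices modulo $k$:
\begin{equation}\label{torusblock}
\cF^\T(\boldsymbol\Delta;\mathbf h;\mathbf q)=\sum_{n\in\N^k}\mathbf q^n
\sum_{|\nu_j|=|\nu_j'|=n_j}\ \prod_{j=1}^kF_{h_j}^{-1}(\nu_j,\nu_j')\,
W_{\Delta_j}\big(L_{-\nu_j'}v_{h_j},L_{-\nu_{j+1}}v_{h_{j+1}}\big).
\end{equation}
The annulus block is
$\cF^\A(\alpha;\beta_1,\beta_2):=\cF^\T\big(\Delta_{\beta_1},\Delta_{\beta_2};
\Delta_\alpha,\Delta_\alpha;\frac q{s_1s_2},qs_1s_2\big)$.

Wu \cite[Theorem 1.1]{Wu} proved that, under the {\bf amplitude bound} $\beta_1,\beta_2\in(0,Q)$,
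\begin{equation}\label{wu}
Z(\beta_1,\beta_2)=\kappa\,q^{-\frac1{12}}\int_0^\infty G^{\mu_1}(Q+iP,\beta_1)\,G^{\mu_2}(Q-iP,\beta_2)\,
q^{\frac{P^2}2}\,\cF^\A(Q+iP;\beta_1,\beta_2)\,dP,
\end{equation}
where $\kappa>0$ is a universal constant. He also treated the case of one vanishing weight. For the
rest of \eqref{seiberg} he pointed out that discrete terms are expected on physical grounds
\cite{ZZ}, and left the question open.

Our main theorem answers it. The isometry $z\mapsto q/z$ exchanges the two circles, so we may assume
$\beta_1\le\beta_2$. Define $\theta\in[0,\frac1\gamma)\cup i\R_+$ by
$\cos(\pi b\theta)=\mu_\partial\sqrt{\sin(\pi b^2)/\mu}$. For $n\in\N$ with $nb^2<1$, set
\begin{multline}\label{Rn}
\mathsf R^{\mu_\partial}_n(\beta):=\Big(-\Gamma(1+b^2)\sqrt{\mu\sin\pi b^2}\Big)^n
\prod_{j=0}^{n-1}\frac{\Gamma(1-b\beta-jb^2)\,\Gamma(\frac{b\beta}2+jb^2)}
{\Gamma(1+(j+1)b^2)\,\Gamma(1-\frac{b\beta}2-jb^2)}\\
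\times\sum_{k=0}^nc_k\,c_{n-k}\cos\big(\pi b\theta(n-2k)\big),\qquad
c_k:=\prod_{j=0}^{k-1}\frac{\sin\big(\pi(\frac{b\beta}2+jb^2)\big)}{\sin\big(\pi(j+1)b^2\big)} .
\end{multline}

\begin{theorem}\label{main}
Let $\beta_1\le\beta_2$ satisfy the Seiberg bound \eqref{seiberg}, and put
$\alpha_n=Q+\frac{\beta_1+n\gamma}2$. Then
\begin{align}\label{mainformula}
Z(\beta_1,\beta_2)={}&\kappa\,q^{-\frac1{12}}\int_0^\infty G^{\mu_1}(Q+iP,\beta_1)\,G^{\mu_2}(Q-iP,\beta_2)\,
q^{\frac{P^2}2}\,\cF^\A(Q+iP;\beta_1,\beta_2)\,dP\nonumber\\
&+2\pi\kappa\,q^{-\frac1{12}}\sum_{n\in\N:\ \beta_1+n\gamma<0}\mathsf R_n^{\mu_1}(\beta_1)\,
G^{\mu_2}(\alpha_n,\beta_2)\,q^{-\frac{(\beta_1+n\gamma)^2}8}\,\cF^\A(\alpha_n;\beta_1,\beta_2).
\end{align}
The integral and all the blocks in this formula converge absolutely.
\end{theorem}

The proof is in Section \ref{sec:bootstrap}. For $\beta_1<0$, the blocks in \eqref{mainformula} have
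a negative external weight, and those in the sum have an imaginary momentum. Their convergence is a
special case of the next theorem, which is proved in Section \ref{sec:convergence}. We write each
weight as $h=\Delta_{Q+iP}=(Q^2+P^2)/4$ with $P\in\C$. The degenerate weights then correspond to
\[
P\in\cK:=\{\pm iy_{r,s}: r,s\ge1\}=\pm i(Q+\Lambda),\qquad y_{r,s}:=rb+sb^{-1}.
\]

\begin{theorem}\label{blocks}
Consider the conformal block of any pants decomposition of a closed surface with marked points
(Definition \ref{def:block}). Its series converges absolutely and locally uniformly when the plumbing
parameters lie in the open unit disc $\D$, the external momenta lie in $\C$, and the internal momenta
lie in $\C\setminus\cK$. The sum is jointly holomorphic there, and it is meromorphic across $\cK$.
The same holds for the torus blocks \eqref{torusblock}, for every $k\ge1$ and $\mathbf q\in\D^k$, and
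for the sphere block \eqref{sphereblock}, for $z\in\D$.
\end{theorem}

In particular the blocks converge for every real momentum, as was expected in \cite{GKRV} for the
sphere four-point block. The next two statements are proved together with Theorem \ref{main}.

\begin{theorem}\label{mero}
The function $Z$ extends meromorphically to $\{\Re\beta_1<Q,\ \Re\beta_2<Q\}$. The extension is
holomorphic where $\Re(\beta_1+\beta_2)>0$.
\end{theorem}

\begin{corollary}\label{degenerate}
If \eqref{seiberg} holds and $\beta_1<0$, then
\[
Z(\beta_1,\beta_2)\sim2\pi\kappa\,G^{\mu_2}\big(Q+\tfrac{\beta_1}2,\beta_2\big)\,
q^{-\frac1{12}-\frac{\beta_1^2}8}\qquad\text{as }q\to0 .
\]
For each such pair of weights, \eqref{wu} is false when $q$ is small.
\end{corollary}

\begin{remark}
We have $\mathsf R_0=1$ and
$\mathsf R_1^{\mu_\partial}(\beta)=-\mu_\partial\int_0^{2\pi}|1-e^{it}|^{-\gamma\beta/2}dt$, which is
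the Coulomb gas integral with one boundary screening charge. In the sum in \eqref{mainformula} we
have $Q-\frac{\beta_2}2<\alpha_n<Q$. So each $G^{\mu_2}(\alpha_n,\beta_2)$ is a true disc correlation
function, and it is positive. The case $\mu=0$ is not considered in this paper.
\end{remark}

\subsection{Outline of the proof}
\begin{itemize}
\item {\bf Step 1.} A block coefficient of level $N$ is a rational function of the momenta. Its
degree is $O(N\log N)$, and its denominator in each internal momentum is
$D_N(P)=\prod_{rs\le N}(P^2+y_{r,s}^2)$. See Section \ref{sec:ward}.
\item {\bf Step 2.} Since $\sum_{rs\le N}y_{r,s}^{-2}=O(\log N)$, the denominator can be absorbed into
a Gaussian weight. An estimate on Hermite functions then bounds such a rational function, at a
complex point, by $e^{o(N)}$ times a Gaussian average over the real line. This is Proposition
\ref{average}, the main new ingredient.
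\item {\bf Step 3.} The pants amplitude is square integrable, and this controls the averages. We
treat the external weights as momenta too, so no condition on them remains. This gives Theorem
\ref{blocks} and a bound at large momenta.
\item {\bf Step 4.} We find the poles, the residues and the growth of $G$ in Section \ref{sec:G}.
\item {\bf Step 5.} We continue both sides of \eqref{wu} in $\beta_1$ and collect the poles that cross
the spectrum line.
\end{itemize}
Section \ref{sec:sphere} applies the same argument to the sphere.

\subsection{Related work}
The closest earlier work is \cite{Wu}, whose formula \eqref{wu} is our starting point. Guillarmou,
Rhodes and Wu \cite{GRW} have since proved the bootstrap on general surfaces with boundary, for
$\gamma<\sqrt2$ when $\mu>0$. Their formula is an integral over the spectrum without discrete terms.
The idea of producing discrete terms by continuation in the weights is due to A.~and
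Al.~Zamolodchikov \cite{ZZ} and was developed by Teschner \cite{Te}. Our contribution is the
convergence and the estimates that justify it.

The idea of deducing convergence of blocks from square integrability of amplitudes is due to
Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV,GKRV21}. There, as well as in \cite{GRW} and in
the global construction of Baverez, Guillarmou, Kupiainen, Rhodes and Xie \cite{BGKRX}, the blocks are
defined for almost every real momentum.

Pointwise convergence was known for some particular blocks. Ghosal, Remy, Sun and Sun treat the torus
one-point block in \cite{GRSS}, and Wu deduced from this the convergence of $\cF^\A$ for real $P$ and
$\beta_i\in[0,Q)$. As described in \cite{GKRV21,GRW}, the work \cite{GRSS2} extends the torus
one-point and sphere four-point blocks to further parameters, including complex momenta. Theorem
\ref{blocks} therefore overlaps with it in these two cases. Using Nekrasov sums, Le Floch proves
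convergence in the unit disc for the torus one-point block with non-real $b$ \cite{LF1}, and a
positive radius of convergence for many sphere and torus blocks at generic parameters \cite{LF2}. We
use none of these pointwise results.

\section{The LCFT on the annulus and on the disc}\label{sec:inputs}
Besides \eqref{wu}, we need two known facts about boundary LCFT. The special functions $\Gamma_b$,
$S_b$ and $\Upsilon_b$ are recalled in the appendix. A function whose argument contains signs $\pm$
stands for the product over all choices of these signs.

\begin{proposition}[{\cite[Propositions 3.8, 3.11 and 6.8]{Wu}}]\label{analytic}
For fixed $\beta_2\in(0,Q)$, the map $\beta_1\mapsto Z(\beta_1,\beta_2)$ is real analytic on
$(-\beta_2,Q)$. The same holds with the indices exchanged.
\end{proposition}

Indeed, the gluing formula of \cite{Wu} writes $Z$ as a constant times the $L^2$ pairing of two
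amplitudes, one for each insertion. The amplitude of weight $\beta$ is holomorphic in a complex
neighbourhood of $(-\infty,Q)$, with values in $e^{\delta\min(c,0)}L^2$ for any
$\delta<\frac12\Re\beta$, where $c$ is the zero mode. So the pairing is holomorphic as long as
$\Re\beta_1+\beta_2>0$.

The next formula was proposed by Hosomichi \cite{Hos} and proved by Ang, Remy, Sun and
Zhu.\footnote{In \cite{ARSZ} it is written for $\mu=1$, with $\theta=2\sigma-Q$, and with an extra
factor $2^{\Delta_\beta-2\Delta_\alpha}$ that comes from their convention for the bulk insertion. We
use the convention of \cite{Hos,Wu}. In it, the zero mode integral gives $G$ the residue $1$ at
$\alpha+\frac\beta2=Q$, in agreement with $\mathsf R_0=1$. A constant rescaling of $G$ in \eqref{wu}
would only change $\kappa$.}

\begin{proposition}[{\cite[Theorem 1.2]{ARSZ}}]
Let $M=\pi\mu\,b^{2-2b^2}\Gamma(b^2)/\Gamma(1-b^2)$. For $\beta\in(0,Q)$ and $-\frac\beta2<\la<0$,
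\begin{align}
G^{\mu_\partial}(Q+\la,\beta)&=\frac{2\pi\,M^{-\frac1\gamma(\la+\frac\beta2)}\,
\Gamma_b(Q-\frac\beta2\pm\la)\,\Gamma_b(Q-\frac\beta2)^3}
{\Gamma_b(-\la)\,\Gamma_b(Q+\la)\,\Gamma_b(Q-\beta)\,\Gamma_b(Q)\,\Gamma_b(\frac\beta2)}\;I(\la,\beta),
\label{hos}\\
I(\la,\beta)&=\int_{i\R}e^{2\pi i\theta t}\,S_b\big(\tfrac\beta4\pm\tfrac\la2\pm t\big)\,\frac{dt}i .
\label{hosint}
\end{align}
\end{proposition}

Both sides of \eqref{hos} are holomorphic in the strip $|\Re\la|<\frac\beta2$; for the left side see
\cite[Section 7]{Wu}. Hence \eqref{hos} also gives the values on the spectrum line that appear in
\eqref{wu}.

\section{Ward's identity and conformal blocks}\label{sec:ward}

\subsection{The pants amplitude}
A {\bf pair of pants} is a triple $\psi=(\psi_1,\psi_2,\psi_3)$ of univalent maps from a neighbourhood
of $\overline\D$ to $\hat\C$, such that the sets $\psi_j(\overline\D)$ are disjoint. Put
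$z_j=\psi_j(0)$ and
\[
\rho_1=|\psi_1'(0)|\,\frac{|z_2-z_3|}{|z_1-z_2|\,|z_1-z_3|},
\]
and define $\rho_2,\rho_3$ cyclically. These numbers are M\"obius invariant, which defines them also
when some $z_j$ is $\infty$.

For $(h_1,h_2,h_3)\in\C^3$ there is a unique linear form $w_\psi$ on
$\cV_{h_1}\otimes\cV_{h_2}\otimes\cV_{h_3}$ that equals $1$ on the product of the highest weight
vectors and satisfies {\bf Ward's identity}. This identity says the following. Let $\xi$ be a rational
vector field with poles only at $z_1,z_2,z_3$, and write
$\psi_j^*\xi=\xi_j(u)\partial_u$ with $\xi_j(u)=\sum_n\xi_{j,n}u^{n+1}$. Then
\begin{equation}\label{ward}
\sum_{j=1}^3\sum_n\xi_{j,n}\,w_\psi\big(L_n^{(j)}x\big)
=\frac{c_{\rm L}}{12}\sum_{j=1}^3\Res_{u=0}\big(\xi_j(u)\{\psi_j,u\}\big)\,w_\psi(x),
\end{equation}
where $L_n^{(j)}$ acts on the $j$-th factor and $\{\psi_j,u\}$ is the Schwarzian derivative. We write
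$w_\psi(\boldsymbol\nu)$ for the value on $\bigotimes_jL_{-\nu_j}v_{h_j}$.

Now let $P\in\R^3$ and $h_j=\Delta_{Q+iP_j}$. The matrices $F_{h_j}$ are then real and positive
definite. For $n\in\N^3$, the norm of the restriction of $w_\psi$ to the levels $(n_1,n_2,n_3)$ is
given by
\begin{equation}\label{wnorm}
\|w_{\psi,n}(P)\|^2=\sum_{|\nu_j|=|\nu_j'|=n_j}w_\psi(\boldsymbol\nu)\,
\overline{w_\psi(\boldsymbol\nu')}\,\prod_{j=1}^3F^{-1}_{h_j}(\nu_j,\nu_j').
\end{equation}
Let $\mathcal H$ be the Hilbert space of LCFT and $\Psi_{Q+iP,\nu,\tilde\nu}$ the generalized
eigenstates of its Hamiltonian. The Plancherel formula of \cite{GKRV} reads
\begin{equation}\label{plancherel}
\|u\|^2_{\mathcal H}=\frac1{2\pi}\sum_{\nu,\tilde\nu,\nu',\tilde\nu'}\int_0^\infty
\langle u|\Psi_{Q+iP,\nu,\tilde\nu}\rangle\langle\Psi_{Q+iP,\nu',\tilde\nu'}|u\rangle\,
F_h^{-1}(\nu,\nu')F_h^{-1}(\tilde\nu,\tilde\nu')\,dP,\qquad h=\Delta_{Q+iP}.
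\end{equation}

\begin{proposition}[{\cite[Theorems 1.5, 4.4 and 11.7]{GKRV21}}]\label{pants}
Equip $\hat\C\setminus\bigcup_j\psi_j(\D)$ with an admissible metric and with the boundary
parametrizations $\psi_j$. Its amplitude belongs to $\mathcal H^{\otimes3}$, and its value on
$\bigotimes_j\Psi_{Q+iP_j,\nu_j,\tilde\nu_j}$ is
\[
C_\psi\prod_{j=1}^3\rho_j^{2h_j}\;\DOZZ(Q+iP_1,Q+iP_2,Q+iP_3)\;
w_\psi(\boldsymbol\nu)\,\overline{w_\psi(\tilde{\boldsymbol\nu})},
\]
where $C_\psi>0$ depends neither on $P$ nor on the Young diagrams.
\end{proposition}

The factor $\prod_j\rho_j^{2h_j}$ is the position dependence of the three-point function in the local
coordinates $\psi_j$. For Ward's identity in terms of vector fields, see also \cite{BGKRX}.

Let $\varphi(x)=x^2\log|x|$, with $\varphi(0)=0$. For $P\in\R^3$ define
\begin{equation}\label{Phi}
\Phi(P)=\sum_{\epsilon,\epsilon'\in\{1,-1\}}\varphi\Big(\frac{P_1+\epsilon P_2+\epsilon'P_3}2\Big)
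-\sum_{j=1}^3\varphi(P_j),\qquad
\Phi_\psi(P)=\Phi(P)+\frac12\sum_{j=1}^3P_j^2\log\rho_j .
\end{equation}
These functions are continuous. They are homogeneous of degree $2$ because
\begin{equation}\label{squares}
\sum_{\epsilon,\epsilon'}\Big(\frac{P_1+\epsilon P_2+\epsilon'P_3}2\Big)^2=|P|^2 .
\end{equation}
The function $\Phi$ is symmetric, and
\begin{equation}\label{Phivalues}
\Phi(x,0,x)=0,\qquad\Phi(x,0,0)=-x^2\log2 .
\end{equation}

\begin{corollary}\label{L4}
For every $\eps>0$,
\[
\sum_{n\in\N^3}\int_{\R^3}\|w_{\psi,n}(P)\|^4\,e^{2\Phi_\psi(P)-\eps|P|^2}\,(P_1P_2P_3)^2\,dP<\infty .
\]
\end{corollary}
\begin{proof}
Apply \eqref{plancherel} in each factor of $\mathcal H^{\otimes3}$ and use $4h_j=Q^2+P_j^2$. This gives
\begin{equation}\label{L4raw}
\int_{\R_+^3}\Big(\sum_n\|w_{\psi,n}(P)\|^2\Big)^2\,
\big|\DOZZ(Q+iP_1,Q+iP_2,Q+iP_3)\big|^2\prod_j\rho_j^{P_j^2}\,dP<\infty .
\end{equation}
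By \eqref{dozz}, the modulus of the DOZZ factor is a constant times
\[
\frac{\prod_j|\Upsilon_b(Q+iP_j)|}{\big|\Upsilon_b\big(\frac Q2+\frac i2(P_1\pm P_2\pm P_3)\big)\big|}.
\]
So the integrand in \eqref{L4raw} is even in each $P_j$. The only real zero of
$x\mapsto\Upsilon_b(Q+ix)$ is a simple zero at $0$. By \eqref{upsasym}, for every $\delta>0$ there are
$c,C>0$ such that, for all real $x$,
\[
|\Upsilon_b(Q+ix)|\ge c\,|x|\,e^{-\varphi(x)+(\frac32-\delta)x^2},\qquad
|\Upsilon_b(\tfrac Q2+ix)|\le Ce^{-\varphi(x)+(\frac32+\delta)x^2}.
\]
By \eqref{squares}, the DOZZ factor has modulus at least $c'|P_1P_2P_3|e^{\Phi(P)-2\delta|P|^2}$. Take
$\delta=\eps/4$.
\end{proof}

\subsection{Definition of the blocks}

\begin{definition}\label{def:block}
Take a finite trivalent graph with a set $E$ of edges (loops are allowed) and a set $E'$ of external
legs. Attach a pair of pants $\psi^v$ to each vertex $v$, with one map for each half-edge at $v$. For
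$P\in\C^{E\cup E'}$ put $h_e=\Delta_{Q+iP_e}$. The conformal block is the series
\[
\cF(P,\mathbf q)=\sum_{n\in\N^E}\cF_n(P)\,\mathbf q^n,\qquad
\cF_n(P)=\sum_{|\nu_e|=|\nu_e'|=n_e}\ \prod_{e\in E}F^{-1}_{h_e}(\nu_e,\nu_e')
\prod_vw_{\psi^v}(\boldsymbol\nu^v).
\]
The two halves of the edge $e$ carry $\nu_e$ and $\nu_e'$, and the legs carry the empty diagram. We
write $\boldsymbol\nu^v$ and $P^v$ for the three diagrams and the three momenta at $v$.
\end{definition}

This is the normalized block in plumbing coordinates of \cite{GKRV21}. The torus blocks are obtained
as follows. For $\varrho\in(0,1)$ and $\delta=\frac{1-\varrho}2$, take the pair of pants
\begin{equation}\label{thin}
\psi_1(u)=\frac1{\varrho u},\qquad\psi_2(u)=1+\delta u,\qquad\psi_3(u)=\varrho u,\qquad\text{so that }
(\rho_1,\rho_2,\rho_3)=(\varrho,\delta,\varrho).
\end{equation}
Apply \eqref{ward} with $\xi=(z^{n+1}-z)\partial_z$ and compare with \eqref{vertex}. We get
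\[
w_\psi(\nu,\emptyset,\nu')=\varrho^{|\nu|+|\nu'|}\,W_{h_2}(L_{-\nu}v_{h_1},L_{-\nu'}v_{h_3}).
\]
Hence a cycle of $k$ such vertices gives $\cF^\T(\mathbf q)=\cF(P,\varrho^{-2}\mathbf q)$. In the same
way, two such vertices joined by one edge give $\cF^{\hat\C}(h,z)=\cF(P,\varrho^{-2}z)$, where
\begin{equation}\label{sphereblock}
\cF^{\hat\C}(h,z)=\sum_{n\ge0}z^n\sum_{|\nu|=|\nu'|=n}
W_{\Delta_3}(v_{\Delta_4},L_{-\nu}v_h)\,F_h^{-1}(\nu,\nu')\,W_{\Delta_2}(L_{-\nu'}v_h,v_{\Delta_1})
\end{equation}
is the sphere four-point block.

\subsection{Degrees and denominators}

\begin{lemma}\label{degree}
The coefficient $w_\psi(\boldsymbol\nu)$ is a polynomial in $(h_1,h_2,h_3)$ of degree at most
$|\nu_1|+|\nu_2|+|\nu_3|$.
\end{lemma}
\begin{proof}
We use induction on the total level. A basis vector of positive level has the form $L_{-n}^{(j)}x$,
where $n\ge1$ and $x$ is a basis vector. Consider the rational vector fields that vanish at the two
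points other than $z_j$, have a pole of order at most $n-1$ at $z_j$, and have no other pole. They
form a space of dimension $n$. The map $\xi\mapsto(\xi_{j,-n},\dots,\xi_{j,-1})$ is injective on this
space, because a holomorphic vector field on $\hat\C$ with three zeros is zero. So the space contains
a field with $\xi_j(u)=u^{1-n}+O(u)$.

For this field, \eqref{ward} writes $w_\psi(L^{(j)}_{-n}x)$ as a combination of $w_\psi(x)$ and of the
$w_\psi(L_m^{(i)}x)$ with $m\ge0$. The coefficients do not depend on the weights. By the commutation
relations, $L_m^{(i)}x$ is a combination of basis vectors of level at most that of $x$, with
coefficients affine in $h_i$. This closes the induction.
\end{proof}

For $N\ge1$ let
\[
D_N(P)=\prod_{r,s\ge1,\ rs\le N}(P^2+y_{r,s}^2),\qquad\text{so that}\quad
\deg D_N\le2N(1+\log N)\le4N^{3/2}.
\]
The next lemma is known, and it underlies Al.~Zamolodchikov's recursion \cite{Za}. We include a proof
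because it is essential that each pair $(r,s)$ occurs only once.

\begin{lemma}\label{shapovalov}
Let $|\nu|=|\nu'|=n\le N$ and $h=\Delta_{Q+iP}$. Then $D_N(P)F_h^{-1}(\nu,\nu')$ is a polynomial in
$P$ of degree at most $\deg D_N$.
\end{lemma}
\begin{proof}
Let $\mathsf p(n)$ be the number of partitions of $n$, let $\ell(\nu)$ be the number of parts of
$\nu$, and let $h_{r,s}=(Q^2-y_{r,s}^2)/4$. We use two classical facts \cite[Lecture 8]{KR}. First,
the determinant of $F_h$ at level $n$ is a nonzero constant times
$\prod_{rs\le n}(h-h_{r,s})^{\mathsf p(n-rs)}$. Second, the matrix
$h^{-(\ell(\nu)+\ell(\nu'))/2}F_h(\nu,\nu')$ tends to a positive diagonal matrix as $h\to+\infty$. By
the second fact $F_h^{-1}$ is bounded at infinity, so only the poles need attention.

Suppose that $b^2$ is irrational, so that the $h_{r,s}$ are distinct. At $h=h_{r,s}$ the radical of
the form contains a nonzero vector $\chi$ of level $rs$. The radical is a submodule. The vectors
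$L_{-\nu}\chi$ are linearly independent, because an enveloping algebra has no zero divisors. So the
corank at level $n$ is at least $k=\mathsf p(n-rs)$. Therefore every cofactor vanishes at $h_{r,s}$ to
order at least $k-1$, while the determinant vanishes to order exactly $k$. The pole of $F_h^{-1}$ is
thus at most simple.

For rational $b^2$, approximate $b$ by values with irrational square. On $P\in\R$, the function
$D_NF_h^{-1}(\nu,\nu')$ is then a pointwise limit of polynomials of degree at most $\deg D_N$. So it
is such a polynomial.
\end{proof}

\section{Convergence of conformal blocks}\label{sec:convergence}

\subsection{From real averages to complex values}
We begin with a weighted polynomial inequality of the classical Nikolskii and Bernstein--Walsh type.

\begin{lemma}\label{hermite}
Let $p$ be a polynomial of degree at most $m$, where $m\ge4$. Let $a>0$, $x_1\in\R$ and
$g(z)=p(z)e^{-a(z-x_1)^2}$. Then for all $z\in\C$,
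\[
|g(z)|\le\sqrt{2a}\,\exp\Big(\sqrt m\,\big(3+2a(\Im z)^2\big)\Big)\int_\R|g(x)|\,dx .
\]
\end{lemma}
\begin{proof}
After an affine change of variable we may take $a=\frac12$ and $x_1=0$. Then $g$ is a combination of
the orthonormal Hermite functions $\phi_k$ with $k\le m$. For $0<t<1$ and $z=x+iy$, Mehler's formula
at the pair $(z,\bar z)$ gives
\[
\sum_{k\ge0}t^k|\phi_k(z)|^2=\frac1{\sqrt{\pi(1-t^2)}}
\exp\Big(-\frac{1-t}{1+t}\,x^2+\frac{1+t}{1-t}\,y^2\Big).
\]
Take $t=1-m^{-1/2}$. Then $t^{-m}\le e^{2\sqrt m}$, $(1-t^2)^{-1/2}\le e^{\sqrt m}$ and
$\frac{1+t}{1-t}\le2\sqrt m$. By the Cauchy--Schwarz inequality,
\[
|g(z)|\le\|g\|_{L^2}\Big(\sum_{k\le m}|\phi_k(z)|^2\Big)^{1/2}
\le\|g\|_{L^2}\,e^{\sqrt m(\frac32+y^2)} .
\]
The case $y=0$, together with $\|g\|_{L^2}^2\le\|g\|_{L^1}\|g\|_{L^\infty}$, gives
$\|g\|_{L^2}\le e^{\frac32\sqrt m}\|g\|_{L^1}$. The two bounds prove the lemma.
\end{proof}

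For $k\in\{0,1,2\}^d$, let $\mathcal R_{N,k}$ be the space of functions
$p(z)/\prod_{j=1}^dD_N(z_j)^{k_j}$, where $p$ is a polynomial of degree at most $16N^{3/2}$ in each
variable.

\begin{proposition}\label{average}
Fix $k\in\{0,1,2\}^d$ and $A,B,\eta,\eps>0$. There is a constant $C$ with the following property. Let
$N\ge1$ and $f\in\mathcal R_{N,k}$. Let $z\in\C^d$ satisfy $|\Im z_j|\le B$ for all $j$, and
$\dist(z_j,\cK)\ge\eta$ whenever $k_j>0$. Then
\[
|f(z)|\le Ce^{\eps N}\int_{\R^d}|f(x)|\,e^{-A|x-\Re z|^2}\prod_{j=1}^dx_j^2\;dx .
\]
\end{proposition}
\begin{proof}
It suffices to treat $d=1$, since we can then apply the result in one variable after another. Write
$z=x_0+iy$. The constants below do not depend on $N$, $f$ or $z$. Since $y_{r,s}\ge b(r+s)$, and
$rs\le N$ implies $r+s\le N+1$, we have
\[
\sigma_N:=\sum_{rs\le N}y_{r,s}^{-2}\le b^{-2}\sum_{j=2}^{N+1}\frac{j-1}{j^2}\le b^{-2}\log(N+1).
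\]

{\bf 1. Bounds on the denominator.} On $\R$ we have $(\log D_N)''\le2\sigma_N$. Put
$\omega=(\log D_N)'(x_0)$, which is real. Taylor's formula gives
\begin{equation}\label{Dupper}
D_N(x)\le D_N(x_0)\,e^{\omega(x-x_0)+\sigma_N(x-x_0)^2},\qquad x\in\R .
\end{equation}
If $y_{r,s}\ge2B$, then
\[
|z^2+y_{r,s}^2|\ge x_0^2+y_{r,s}^2-B^2\ge(x_0^2+y_{r,s}^2)\,e^{-2B^2/y_{r,s}^2}.
\]
Only finitely many pairs have $y_{r,s}<2B$. For these, the ratio
$|z^2+y_{r,s}^2|/(x_0^2+y_{r,s}^2)$ is bounded below by a positive constant when
$\dist(z,\cK)\ge\eta$. Hence, if $k>0$,
\begin{equation}\label{Dlower}
|D_N(z)|\ge C^{-1}e^{-2B^2\sigma_N}D_N(x_0).
\end{equation}

{\bf 2. The case $|z|\ge\frac12$.} Write $f=p/D_N^k$, let $a=A+k\sigma_N$, and put
\[
g(\zeta)=D_N(x_0)^{-k}\,\zeta^2p(\zeta)\,e^{-k\omega(\zeta-x_0)-a(\zeta-x_0)^2}.
\]
By \eqref{Dupper}, $|g(x)|\le x^2|f(x)|e^{-A(x-x_0)^2}$ for real $x$. Since $z-x_0$ is purely
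imaginary, the exponential factor in $g(z)$ has modulus at least $1$. So \eqref{Dlower} gives
$|z|^2|f(z)|\le Ce^{4B^2\sigma_N}|g(z)|$. After completing the square, Lemma \ref{hermite} applies to
$g$ with $m=18N^{3/2}$. As $a\le C\log(N+1)$, we obtain
\begin{equation}\label{step2}
|z|^2|f(z)|\le C\exp\big(CN^{3/4}\log(N+1)\big)\int_\R|f(x)|\,e^{-A(x-x_0)^2}x^2\,dx .
\end{equation}
The exponent is $o(N)$, so this proves the claim when $|z|\ge\frac12$.

{\bf 3. The case $|z|<\frac12$.} The closed unit disc is at distance $Q-1>1$ from $\cK$. By the
maximum principle, $|f(z)|\le|f(\zeta)|$ for some $\zeta$ with $|\zeta|=1$. Apply \eqref{step2} at
$\zeta$, with $B=\eta=1$ and with $2A$ in place of $A$. Then use
$2(x-\Re\zeta)^2\ge(x-x_0)^2-8$.
\end{proof}

\subsection{Proof of Theorem \ref{blocks}}
We need an elementary inequality. Let $\Theta$ be continuous on $\R^d$ and homogeneous of degree $2$.
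For every $\eps>0$ there is $A>0$ such that
\begin{equation}\label{homog}
|\Theta(x)-\Theta(x_0)|\le\eps|x_0|^2+A|x-x_0|^2,\qquad x,x_0\in\R^d .
\end{equation}
If $|x-x_0|\le\delta|x_0|$ with $\delta$ small, this follows from uniform continuity near the unit
sphere. Otherwise $|x|$ and $|x_0|$ are both at most $(1+\delta^{-1})|x-x_0|$.

\begin{proposition}\label{coefficient}
In the setting of Definition \ref{def:block}, fix $B,\eta,\eps>0$. There is a constant $C$ such that
\[
|\cF_n(P)|\le C\exp\Big(\eps|n|+\eps|P|^2-\frac12\sum_v\Phi_{\psi^v}(\Re P^v)\Big)
\]
for all $n\in\N^E$ and all $P$ that satisfy $|\Im P_e|\le B$ for $e\in E\cup E'$ and
$\dist(P_e,\cK)\ge\eta$ for $e\in E$. Here $|n|=\sum_en_e$.
\end{proposition}
\begin{proof}
Since $\eps$ is arbitrary, we may replace it by a fixed multiple at each step. For a multi-index $n$
put $N=\max(1,|n|)$.

{\bf 1. One pair of pants at real momenta.} Let $n\in\N^3$. By \eqref{wnorm} and Lemmas \ref{degree}
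and \ref{shapovalov}, the function $P\mapsto\|w_{\psi,n}(P)\|^4$ is the restriction to $\R^3$ of an
element of $\mathcal R_{N,(2,2,2)}$. Indeed its numerator has degree at most
$8N+2\deg D_N\le16N^{3/2}$ in each variable. Apply \eqref{homog} to $2\Phi_\psi(x)-\eps|x|^2$. This
gives $A$ such that
\[
e^{-A|x-P|^2}\le e^{2\eps|P|^2-2\Phi_\psi(P)}\;e^{2\Phi_\psi(x)-\eps|x|^2},\qquad x,P\in\R^3 .
\]
Proposition \ref{average} and Corollary \ref{L4} now yield
\begin{equation}\label{wbound}
\|w_{\psi,n}(P)\|^4\le Ce^{\eps N+2\eps|P|^2-2\Phi_\psi(P)},\qquad P\in\R^3 .
\end{equation}

{\bf 2. The block at real momenta.} Let $n\in\N^E$ and $x\in\R^{E\cup E'}$. For each edge, choose a
real basis of level $n_e$ that is orthonormal for the Shapovalov form. In these bases $\cF_n(x)$ is a
sum of $\prod_e\mathsf p(n_e)\le e^{C\sqrt N}$ terms. Each term is a product, over the vertices, of
values of $w_{\psi^v}$ on unit vectors. By \eqref{wbound},
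\[
|\cF_n(x)|\le Ce^{\eps N+\Theta(x)},\qquad\Theta(x):=\eps|x|^2-\frac12\sum_v\Phi_{\psi^v}(x^v).
\]

{\bf 3. Complex momenta.} By Lemmas \ref{degree} and \ref{shapovalov}, we have
$\cF_n\in\mathcal R_{N,k}$, with $k_e=1$ on $E$ and $k_e=0$ on $E'$. Let $A$ be given by \eqref{homog}
for $\Theta$, and apply Proposition \ref{average} with $A+1$. We get
\[
|\cF_n(P)|\le Ce^{2\eps N+\Theta(\Re P)+\eps|\Re P|^2}\int e^{-|x-\Re P|^2}\prod_ex_e^2\;dx .
\]
The last integral is a polynomial in $\Re P$, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blocks}]
By Proposition \ref{coefficient}, $|\cF_n(P)|\le C_\eps e^{\eps|n|}$ for every $\eps>0$, uniformly on
compact subsets of $(\C\setminus\cK)^E\times\C^{E'}$. This gives the convergence and the holomorphy for
$\mathbf q\in\D^E$.

At a point $P_e=\pm iy$ of $\cK$, the pole of $\cF_n$ has order at most $\#\{(r,s):y_{r,s}=y\}$, which
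does not depend on $n$. Multiply by the corresponding powers of $P_e\mp iy$. The series then converges
uniformly on the distinguished boundary of a small polydisc, and hence inside it. So the sum is
meromorphic.

For $\cF^\T$ and $\cF^{\hat\C}$, use the pants \eqref{thin} and let $\varrho\uparrow1$.
\end{proof}

\begin{corollary}\label{largeP}
Fix $B,\eta,\eps>0$ and $q_0<1$, and let the external weights vary in a compact subset of $\C$. There
is a constant $C$ such that, for $|\Im P|\le B$, $\dist(P,\cK)\ge\eta$, $q\le q_0$ and $|z|\le q_0$,
\[
|\cF^\A(Q+iP;\beta_1,\beta_2)|\le Ce^{\eps|P|^2},\qquad
|\cF^{\hat\C}(\Delta_{Q+iP},z)|\le C\,2^{(\Re P)^2}e^{\eps|P|^2}.
\]
\end{corollary}
\begin{proof}
We may assume $q_0e^{3\eps}<1$. Use the pants \eqref{thin} with $\varrho=e^{-\eps}$, and put
$x=\Re P$. For $\cF^\A$, both vertices have $\Re P^v=(x,O(1),x)$. By \eqref{Phivalues} and
\eqref{homog}, $\Phi_{\psi^v}(\Re P^v)\ge-2\eps x^2-C$. Proposition \ref{coefficient} then gives
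\[
|\cF^\A|\le Ce^{3\eps|P|^2}\sum_{n\in\N^2}(q_0e^{3\eps})^{|n|}.
\]
For $\cF^{\hat\C}$, each vertex has one momentum equal to $P$ and two bounded momenta. So
$\Phi_{\psi^v}(\Re P^v)\ge-x^2\log2-2\eps x^2-C$, and we conclude in the same way.
\end{proof}

\section{Properties of the bulk-boundary correlator}\label{sec:G}

\subsection{Continuation of contour integrals}
We record the standard continuation of Mellin--Barnes integrals in the form that we use. Let
$X\subset\C^d$ be open and convex, and let $a_1,\dots,a_J$ be affine functions on $X$. We call the
points $t=a_j(x)-l$ with $l\in\Lambda$ {\bf left poles}, and their negatives {\bf right poles}. Assume
that the set $X_0=\{x\in X:\Re a_j(x)<0\text{ for all }j\}$ is not empty. Let $X'$ be the set of
$x\in X$ at which no left pole equals a right pole. Its complement is a locally finite union of
hyperplanes.

\begin{lemma}\label{MB}
Let $f(t,x)$ be meromorphic on $\C\times X$ and holomorphic away from the left and right poles. Assume
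that $f$ decays exponentially as $|\Im t|\to\infty$, locally uniformly in $(\Re t,x)$. Then the function
$\mathcal J(x)=\int_{i\R}f(t,x)\frac{dt}i$ on $X_0$ extends meromorphically to $X$, and it is
holomorphic on $X'$. If $x\in X'$ and the line $\Re t=\tau$ contains no left or right pole, then
\begin{equation}\label{MBformula}
\mathcal J(x)=\int_{\tau+i\R}f(t,x)\,\frac{dt}i
+2\pi\sum_{\substack{t\ \rm left\\ \Re t>\tau}}\Res_tf
-2\pi\sum_{\substack{t\ \rm right\\ \Re t<\tau}}\Res_tf .
\end{equation}
\end{lemma}
\begin{proof}
Both sums are finite. By the residue theorem the right side does not depend on $\tau$. On $X_0$ it is
the original integral, as we see by taking $\tau=0$.

Near a given point of $X$ we can keep $\tau$ fixed, and the integral is then holomorphic. Each residue
is a holomorphic function divided by a product of differences of poles, so it is meromorphic in $x$.
Near a point of $X'$, the two sums are integrals over fixed small circles, so they are holomorphic.
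\end{proof}

Suppose that one left pole and one right pole collide. Exactly one of them appears in
\eqref{MBformula}, and the sum of their residues stays holomorphic. So, up to a holomorphic function,
\begin{equation}\label{pinch}
\text{a colliding pair contributes $2\pi$ times the residue at its left pole.}
\end{equation}

\subsection{Poles, residues and growth}
We drop the superscript $\mu_\partial$ in this subsection.

\begin{proposition}\label{Gprop}
The function $G(Q+\la,\beta)$ extends meromorphically to $\la\in\C$, $\Re\beta<Q$, and has the following
properties.
\begin{enumerate}
\item[(1)] Its poles lie on the lines $\pm\la=-\frac\beta2-l$ and $\pm\la=\frac\beta2-Q-l$, with
$l\in\Lambda$.
\item[(2)] It vanishes along $\la=0$, and
$M^{\la/\gamma}\Gamma_b(-\la)\Gamma_b(Q+\la)\,G(Q+\la,\beta)$ is even in $\la$.
\item[(3)] If $n\in\N$ and $nb^2<1$, the poles along $\pm\la=-\frac\beta2-nb$ are at most simple. As a
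meromorphic function of $\beta$, the residue at $\la=-\frac\beta2-nb$ is $\mathsf R_n(\beta)$.
\item[(4)] Let $\eps>0$, let $\beta$ vary in a compact set, and let $\Re\la$ be bounded. Then
$|G(Q+\la,\beta)|\le Ce^{\eps|\la|^2}$ when $|\Im\la|$ is large.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $u=\frac\beta4+\frac\la2$ and $u'=\frac\beta4-\frac\la2$. The integrand in \eqref{hosint} is
$f=e^{2\pi i\theta t}S_b(u\pm t)S_b(u'\pm t)$. Its left poles are $-u-l$ and $-u'-l$ with
$l\in\Lambda$. We have $\Re\beta-2Q+2|\Re\theta|<-Q+b^{-1}=-b$. So \eqref{Sbound} gives
\begin{equation}\label{fbound}
|f|\le Ce^{C|\la|}\,e^{-\pi b|\Im t|}
\end{equation}
when $\Re t$, $\Re\la$ and $\beta$ are bounded and $t$ keeps a fixed distance from the poles. By Lemma
\ref{MB}, $I$ is meromorphic, with poles only where $\frac\beta2\pm\la\in-\Lambda$ or
$\frac\beta2\in-\Lambda$.

(1) Let $m(l)=\#\{(j,k)\in\N^2:jb+kb^{-1}=l\}$. This is the order of the pole of $\Gamma_b$, and of
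$S_b$, at $-l$. At a generic point of the line $\frac\beta2=-l$, the colliding pairs have orders
$m(l_1)$ and $m(l_2)$ with $l_1+l_2=l$. By \eqref{pinch}, such a pair gives $I$ a pole of order at most
$m(l_1)+m(l_2)-1$. This is at most $m(l)$, because $|U+V|\ge|U|+|V|-1$ for finite nonempty sets
$U,V\subset\Z^2$. So the factor $1/\Gamma_b(\frac\beta2)$ in \eqref{hos} cancels this pole. For
$\Re\beta<Q$, the only poles of the prefactor in \eqref{hos} come from
$\Gamma_b(Q-\frac\beta2\pm\la)$. This proves (1).

(2) This is visible in \eqref{hos}, since $I$ is even in $\la$ and $1/\Gamma_b(-\la)$ vanishes at $0$.

(3) Since $nb<b^{-1}$, the only elements of $\Lambda$ in $[0,nb]$ are the numbers $kb$, and
$m(kb)=1$ for each of them. At a generic point of the line $2u=-nb$, the colliding pairs are therefore
the simple poles $-u-kb$ and $u+(n-k)b$, for $0\le k\le n$. Let $e_k$ be the residue of $S_b$ at $-kb$.
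By \eqref{pinch}, $I$ differs by a holomorphic function from
\[
2\pi\sum_{k=0}^ne_k\,e^{-2\pi i\theta(u+kb)}\,S_b(2u+kb)\,S_b\big(\tfrac\beta2+kb\big)\,S_b(-\la-kb).
\]
As $2u=\la+\frac\beta2$, the pole in $\la$ is simple, with residue
\[
2\pi\sum_{k=0}^ne_k\,e_{n-k}\,e^{\pi ib\theta(n-2k)}\,
S_b\big(\tfrac\beta2+kb\big)\,S_b\big(\tfrac\beta2+(n-k)b\big).
\]
The shift equation \eqref{shift} and the value $e_0=\frac1{2\pi}$ give
$e_kS_b(\frac\beta2+kb)=\frac{(-1)^k}{2\pi}c_kS_b(\frac\beta2)$. Multiplying by the prefactor in
\eqref{hos}, we find that the residue of $G$ is
\[
(-1)^nM^{\frac n2}\,\frac{\Gamma_b(Q-\beta-nb)}{\Gamma_b(Q-\beta)}\,
\frac{\Gamma_b(Q+nb)}{\Gamma_b(Q)}\,
\frac{\Gamma_b(Q-\frac\beta2)}{\Gamma_b(Q-\frac\beta2-nb)}\,
\frac{\Gamma_b(\frac\beta2)}{\Gamma_b(\frac\beta2+nb)}
\sum_{k=0}^nc_kc_{n-k}\cos\big(\pi b\theta(n-2k)\big).
\]
By \eqref{shift}, the four ratios multiply to $b^{n(1+b^2)}$ times the product over $j$ in the first
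line of \eqref{Rn}. Finally $M^{1/2}b^{1+b^2}=\Gamma(1+b^2)\sqrt{\mu\sin\pi b^2}$, so the residue is
$\mathsf R_n(\beta)$. The pole along the opposite line is also at most simple, because $I$ is even.

(4) By \eqref{gammaasym}, the prefactor in \eqref{hos} is $e^{O(|\la|\log|\la|)}$. Suppose first that
$\dist(\frac\beta2,-\Lambda)\ge\eta$ for some fixed $\eta>0$. A fixed vertical strip contains a bounded
number of poles of $f$. For large $|\Im\la|$, their mutual distances are bounded below. We can also
choose $\tau\in[0,1]$ so that the line $\Re t=\tau$ keeps a fixed distance from all of them. Write the
residues in \eqref{MBformula} as integrals over circles of a fixed small radius. Then \eqref{fbound}
gives $|I|\le Ce^{C|\la|}$. The remaining values of $\beta$ follow from the maximum principle in
$\beta$, since by (1) the function $G$ has no pole when $|\Im\la|$ is large.
\end{proof}

\section{The conformal bootstrap formula with discrete terms}\label{sec:bootstrap}
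On $X=\{\Re\beta_1<Q,\ \Re\beta_2<Q\}$ consider
\[
H(\la)=H(\la;\beta_1,\beta_2):=G^{\mu_1}(Q+\la,\beta_1)\,G^{\mu_2}(Q-\la,\beta_2)\,
q^{-\frac{\la^2}2}\,\cF^\A(Q+\la;\beta_1,\beta_2).
\]
By Theorem \ref{blocks} and Proposition \ref{Gprop}, $H$ is meromorphic on $\C\times X$ and even in
$\la$. Its poles are among the left poles
\begin{equation}\label{leftpoles}
-\tfrac{\beta_j}2-l,\qquad\tfrac{\beta_j}2-Q-l,\qquad-Q-l\qquad(j=1,2,\ l\in\Lambda)
\end{equation}
and their negatives. By Corollary \ref{largeP} and Proposition \ref{Gprop}(4),
\begin{equation}\label{Hdecay}
|H(\la)|\le C\,q^{(\Im\la)^2/4}\qquad\text{for large }|\Im\la|,
\end{equation}
locally uniformly in $(\Re\la,\beta_1,\beta_2)$. So Lemma \ref{MB} applies, with
$X_0=\{0<\Re\beta_j<Q\}$. It shows that
\[
\mathcal Z(\beta_1,\beta_2):=\frac\kappa2\,q^{-\frac1{12}}\int_{i\R}H(\la)\,\frac{d\la}i
\]
extends meromorphically from $X_0$ to $X$. By \eqref{wu}, $\mathcal Z=Z$ on $(0,Q)^2$.

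\subsection{Proof of Theorem \ref{mero}}
Let $X_+=X\cap\{\Re(\beta_1+\beta_2)>0\}$. On $X_+$ we have $|\Re\beta_j|<Q$. So in
\eqref{leftpoles}, the poles of the first kind have real part less than $\frac Q2$, and the others have
real part less than $-\frac Q2$. Two left poles can therefore sum to zero only if both are of the first
kind. They must also have the same index $j$, since $\Re(\beta_1+\beta_2)>0$. Hence $\mathcal Z$ is
holomorphic on $X_+$ away from the hyperplanes $\beta_j\in-\Lambda$.

Fix $\beta_2\in(0,Q)$. The function $\mathcal Z(\cdot,\beta_2)$ is meromorphic on $\{\Re\beta_1<Q\}$,
and it equals $Z(\cdot,\beta_2)$ on $(0,Q)$. By Proposition \ref{analytic},
\begin{equation}\label{ZZ}
Z(\beta_1,\beta_2)=\mathcal Z(\beta_1,\beta_2)\qquad\text{for }\beta_1\in(-\beta_2,Q)\setminus(-\Lambda).
\end{equation}
Let $l\in\Lambda$ with $l<Q$. For each $\beta_2\in(l,Q)$, the left side of \eqref{ZZ} stays bounded as
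$\beta_1\to-l$. So the Laurent coefficients of negative order of $\mathcal Z$ along $\beta_1=-l$ vanish
for these $\beta_2$, and hence identically. Thus $\beta_1=-l$ is not a pole. The same argument applies
with the indices exchanged. It follows that $\mathcal Z$ is holomorphic on $X_+$ and equals $Z$ on the
whole range \eqref{seiberg}. \qed

\subsection{Proof of Theorem \ref{main}}
The hypotheses imply $\beta_2\in(0,Q)$ and $\beta_1\in(-\beta_2,Q)$. We fix $\beta_2$ and let $\beta_1$
vary in this interval.

{\bf 1. The case $\beta_1\notin-\Lambda$.} No left pole equals a right pole, as we saw above. No pole
lies on $i\R$, because $2\Lambda\subset\Lambda$. So we may use \eqref{MBformula} with $\tau=0$.

A left pole with positive real part has the form $-\frac{\beta_1}2-l$ with
$l<-\frac{\beta_1}2<\frac Q2<b^{-1}$. These poles are therefore exactly the points
\[
\la_n=-\tfrac{\beta_1}2-nb,\qquad\beta_1+n\gamma<0,
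\]
and they satisfy $nb^2<1$. Since $0<\la_n<\frac{\beta_2}2$, the last three factors of $H$ are
holomorphic at $\la_n$. Also $Q-\la_n=\alpha_n$ and $\Delta_{Q+\la_n}=\Delta_{\alpha_n}$. By Proposition
\ref{Gprop}(3),
\[
\Res_{\la_n}H=\mathsf R_n^{\mu_1}(\beta_1)\,G^{\mu_2}(\alpha_n,\beta_2)\,
q^{-\frac{(\beta_1+n\gamma)^2}8}\,\cF^\A(\alpha_n;\beta_1,\beta_2).
\]
As $H$ is even, its residue at the right pole $-\la_n$ is the opposite number. So \eqref{MBformula} and
\eqref{ZZ} give
\[
Z(\beta_1,\beta_2)=\frac\kappa2\,q^{-\frac1{12}}
\Big(2\int_0^\infty H(iP)\,dP+4\pi\sum_{n:\ \la_n>0}\Res_{\la_n}H\Big),
\]
which is \eqref{mainformula}.

{\bf 2. The remaining values.} Finitely many values $\beta_*\in-\Lambda$ of $\beta_1$ remain. Since $Z$
is continuous in $\beta_1$, it suffices to show that the right side of \eqref{mainformula} is
continuous at each of them.

We start with the sum. If $n\gamma<Q$, then $\mathsf R_n$ is continuous on $(-Q,-n\gamma]$. Indeed, on
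this interval and for $0\le j<n$, we have $\frac{b\beta}2+jb^2\in(-1,0)$ and $1-b\beta-jb^2>0$. So the
$n$-th term is continuous for $\beta_1<-n\gamma$. It tends to $0$ as $\beta_1\uparrow-n\gamma$, because
$\alpha_n\to Q$ and $G^{\mu_2}(Q,\beta_2)=0$. Hence the sum is continuous.

We turn to the integral. For each $P>0$, $H(iP)$ is continuous in $\beta_1$, and \eqref{Hdecay} controls
large $P$. The only possible singularity on $i\R$ is at $\la=0$, and it occurs only if
$\beta_*=-n\gamma$ for some $n$. Near the point $(\la,\beta_1)=(0,-n\gamma)$, parts (1)--(3) of
Proposition \ref{Gprop} give
\[
H(\la)=\frac{\la^2}{\la^2-\la_n^2}\,\tilde H(\la,\beta_1)
\]
with $\tilde H$ holomorphic. Here each of the two correlators contributes one factor $\la$. For $\la=iP$
and real $\beta_1$, the fraction equals $P^2/(P^2+\la_n^2)\le1$. So the integral converges absolutely at
$\beta_*$, and it is continuous there by dominated convergence. \qed

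\begin{proof}[Proof of Corollary \ref{degenerate}]
The bound in Corollary \ref{largeP} is uniform for $q\le\frac12$. So the integral in
\eqref{mainformula}, without its prefactor, stays bounded as $q\to0$. Each block in the sum tends to
$1$. The term $n=0$ dominates, since $\mathsf R_0=1$ and $G^{\mu_2}(\alpha_0,\beta_2)>0$.
\end{proof}

\section{The four-point function on the sphere}\label{sec:sphere}
Fix $0<|z|<1$ and let
$Z^{\hat\C}(\boldsymbol\alpha)=\langle V_{\alpha_1}(0)V_{\alpha_2}(z)V_{\alpha_3}(1)V_{\alpha_4}(\infty)\rangle$,
normalized as in \cite{GKRV}. It is real analytic in the Seiberg range $\alpha_j<Q$,
$\sum_j\alpha_j>2Q$ \cite[Theorem 6.1]{KRV}. Take $\Delta_j=\Delta_{\alpha_j}$ in \eqref{sphereblock}.
With $h=\Delta_{Q+\la}$, put
\[
H^{\hat\C}(\la)=\DOZZ(\alpha_1,\alpha_2,Q-\la)\,\DOZZ(\alpha_3,\alpha_4,Q+\la)\,
|z|^{2(h-\Delta_1-\Delta_2)}\,\cF^{\hat\C}(h,z)\,\cF^{\hat\C}(h,\bar z).
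\]
By \cite[Theorem 1.1]{GKRV},
\begin{equation}\label{gkrv}
Z^{\hat\C}(\boldsymbol\alpha)=\frac1{8\pi}\int_0^\infty H^{\hat\C}(iP)\,dP
\qquad\text{if }\alpha_j<Q,\quad\alpha_1+\alpha_2>Q,\quad\alpha_3+\alpha_4>Q .
\end{equation}
Let $\mathcal L$ be the set of numbers
\[
\epsilon(Q-\alpha_j)+\epsilon'(Q-\alpha_{j+1})-Q-2l,\qquad
j\in\{1,3\},\quad\epsilon,\epsilon'\in\{1,-1\},\quad l\in\Lambda .
\]

\begin{theorem}
The function $Z^{\hat\C}$ extends meromorphically to $\boldsymbol\alpha\in\C^4$. For all
$\boldsymbol\alpha$ in the Seiberg range, outside a locally finite union of hyperplanes,
\[
Z^{\hat\C}(\boldsymbol\alpha)=\frac1{8\pi}\int_0^\infty H^{\hat\C}(iP)\,dP
+\frac14\sum_{\la\in\mathcal L,\ \la>0}\Res_\la H^{\hat\C}.
\]
\end{theorem}
\begin{proof}
By \eqref{dozz} and Theorem \ref{blocks}, $H^{\hat\C}$ is meromorphic on $\C\times\C^4$ and even in
$\la$. Its poles are among the left poles $\mathcal L\cup(-Q-\Lambda)$ and their negatives.

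Let $x=\Im\la$ be large in absolute value, with $\Re\la$ and $\boldsymbol\alpha$ bounded. By
\eqref{upsasym}, each DOZZ factor is at most $2^{-x^2}e^{o(x^2)}$ in modulus. By Corollary \ref{largeP},
each block is at most $2^{x^2}e^{o(x^2)}$. So $|H^{\hat\C}|\le|z|^{x^2/2}e^{o(x^2)}$, and Lemma
\ref{MB} applies on $X=\C^4$.

Under the conditions in \eqref{gkrv}, all left poles are negative, so
$Z^{\hat\C}=\frac1{16\pi}\mathcal J$ there. The Seiberg range is convex, so this equality extends to it
by analyticity. Now use \eqref{MBformula} with $\tau=0$, together with the evenness of $H^{\hat\C}$.
\end{proof}

\appendix
\section{Special functions}
The following facts are standard; see \cite{Ru,Sp} and the appendices of \cite{ARSZ,Wu}.

\medskip\noindent{\bf The double gamma and double sine functions.}
The function $\Gamma_b$ is meromorphic and has no zeros. Its poles are the points $-l$ with
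$l\in\Lambda$, of order $\#\{(j,k)\in\N^2:jb+kb^{-1}=l\}$. One sets
$S_b(x)=\Gamma_b(x)/\Gamma_b(Q-x)$. Then $\Res_0S_b=\frac1{2\pi}$ and
\begin{equation}\label{shift}
\frac{\Gamma_b(x)}{\Gamma_b(x+b)}=\frac{\Gamma(bx)\,b^{\frac12-bx}}{\sqrt{2\pi}},\qquad
S_b(x+b)=2\sin(\pi bx)\,S_b(x).
\end{equation}
Let $a$ and $x$ be real, with $a$ bounded. Uniformly in $a$, as $|x|\to\infty$,
\begin{equation}\label{gammaasym}
\log|\Gamma_b(a+ix)|=\tfrac12x^2\log|x|-\tfrac34x^2+O(|x|\log|x|).
\end{equation}
If $a+ix$ keeps a fixed distance from $-\Lambda$, then
\begin{equation}\label{Sbound}
|S_b(a+ix)|\le Ce^{\pi(a-\frac Q2)|x|}.
\end{equation}

\noindent{\bf The DOZZ formula.}
The function $\Upsilon_b(x)=1/(\Gamma_b(x)\Gamma_b(Q-x))$ is entire, with zeros on
$(-\Lambda)\cup(Q+\Lambda)$. By \eqref{gammaasym},
\begin{equation}\label{upsasym}
\log|\Upsilon_b(a+ix)|=-x^2\log|x|+\tfrac32x^2+O(|x|\log|x|).
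\end{equation}
The DOZZ formula, proved in \cite{KRV}, can be written as
\begin{equation}\label{dozz}
\DOZZ(Q+\la_1,Q+\la_2,Q+\la_3)=M^{-\frac{Q+\la_1+\la_2+\la_3}\gamma}\;
\frac{\Upsilon_b'(0)\prod_{j=1}^3\Upsilon_b(Q+\la_j)}
{\Upsilon_b\big(\frac{Q+\la_1\pm\la_2\pm\la_3}2\big)} .
\end{equation}

\begin{thebibliography}{GKRV21}\small
\bibitem[ARSZ]{ARSZ} M.~Ang, G.~Remy, X.~Sun, T.~Zhu, \emph{Derivation of all structure constants for
boundary Liouville CFT}, arXiv:2305.18266.
\bibitem[BGKRX]{BGKRX} G.~Baverez, C.~Guillarmou, A.~Kupiainen, R.~Rhodes, Y.~Xie, \emph{Virasoro
conformal blocks and modular functor from Liouville CFT}, arXiv:2610.03540.
\bibitem[DKRV]{DKRV} F.~David, A.~Kupiainen, R.~Rhodes, V.~Vargas, \emph{Liouville quantum gravity on
the Riemann sphere}, Comm. Math. Phys. 342 (2016).
\bibitem[GRSS]{GRSS} P.~Ghosal, G.~Remy, X.~Sun, Y.~Sun, \emph{Probabilistic conformal blocks for
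Liouville CFT on the torus}, arXiv:2003.03802.
\bibitem[GRSS2]{GRSS2} P.~Ghosal, G.~Remy, X.~Sun, Y.~Sun, \emph{Analyticity and symmetry of Virasoro
conformal blocks via Liouville CFT}, as cited in \cite{GKRV21,GRW}.
\bibitem[GKRV]{GKRV} C.~Guillarmou, A.~Kupiainen, R.~Rhodes, V.~Vargas, \emph{Conformal bootstrap in
Liouville theory}, Acta Math. 233 (2024), arXiv:2005.11530.
\bibitem[GKRV21]{GKRV21} C.~Guillarmou, A.~Kupiainen, R.~Rhodes, V.~Vargas, \emph{Segal's axioms and
bootstrap for Liouville theory}, arXiv:2112.14859.
\bibitem[GRW]{GRW} C.~Guillarmou, R.~Rhodes, B.~Wu, \emph{Conformal bootstrap for surfaces with
boundary in Liouville CFT. Part 1: Segal axioms}, arXiv:2408.13133; \emph{Part II: spectral resolution
and bootstrap}, arXiv:2610.03539.
\bibitem[Hos]{Hos} K.~Hosomichi, \emph{Bulk-boundary propagator in Liouville theory on a disc}, JHEP 11
(2001) 044.
\bibitem[KR]{KR} V.~Kac, A.~Raina, \emph{Bombay lectures on highest weight representations of infinite
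dimensional Lie algebras}, World Scientific, 1987.
\bibitem[KRV]{KRV} A.~Kupiainen, R.~Rhodes, V.~Vargas, \emph{Integrability of Liouville theory: proof
of the DOZZ formula}, Ann. of Math. 191 (2020).
\bibitem[LF1]{LF1} B.~Le Floch, \emph{Convergence of Nekrasov instanton sum with adjoint matter},
arXiv:2602.19425.
\bibitem[LF2]{LF2} B.~Le Floch, \emph{Convergence of Nekrasov instanton sum for unitary quivers},
arXiv:2606.31953.
\bibitem[Pol]{Pol} A.~M.~Polyakov, \emph{Quantum geometry of bosonic strings}, Phys. Lett. B 103 (1981).
\bibitem[Remy]{Remy} G.~Remy, \emph{Liouville quantum gravity on the annulus}, J. Math. Phys. 59 (2018).
\bibitem[Ru]{Ru} S.~Ruijsenaars, \emph{First order analytic difference equations and integrable quantum
systems}, J. Math. Phys. 38 (1997).
\bibitem[Sp]{Sp} M.~Spreafico, \emph{On the Barnes double zeta and Gamma functions}, J. Number Theory
129 (2009).
\bibitem[Te]{Te} J.~Teschner, \emph{Liouville theory revisited}, Class. Quantum Grav. 18 (2001),
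arXiv:hep-th/0104158.
\bibitem[Wu]{Wu} B.~Wu, \emph{Conformal bootstrap on the annulus in Liouville CFT}, arXiv:2203.11830.
\bibitem[Za]{Za} Al.~B.~Zamolodchikov, \emph{Conformal symmetry in two dimensions: an explicit
recurrence formula for the conformal partial wave amplitude}, Comm. Math. Phys. 96 (1984).
\bibitem[ZZ]{ZZ} A.~B.~Zamolodchikov, Al.~B.~Zamolodchikov, \emph{Structure constants and conformal
bootstrap in Liouville field theory}, Nucl. Phys. B 477 (1996).
\end{thebibliography}

\end{document}
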